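\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{{\bf 1}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Failure of associativity for weight modules]{Failure of associativity for weight modules of higher rank affine vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
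\subjclass[2020]{Primary 17B69, Secondary 17B67, 81R10}
\keywords{affine vertex algebras; weight modules; admissible levels; intertwining operators; vertex tensor categories}

\begin{abstract}
Weight modules for $sl_2$ at an admissible level form a vertex tensor category. We show that this fails in higher rank, and that enlarging the category does not help. Let $\g$ be simply-laced of rank at least three, and let $k\notin\Z_{\ge-1}$ be non-critical. Then associativity of intertwining operators fails in every category of $L_k(\g)$--modules which is closed under subquotients and contains the irreducible weight modules with finite-dimensional weight spaces. The obstruction is an explicit four-point function with a singularity at the harmonic cross-ratio. For $sl_3$ and $2k+3\notin\Z_{\ge0}$ we find a six-point function of irreducible relaxed highest weight modules which is singular at a configuration of distinct points.
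\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem in logarithmic conformal field theory is to understand the fusion of modules for a simple affine vertex algebra $L_k(\g)$ at a non-integrable level. Already for $\g=sl_2$, fusion leads out of the positive energy modules. Gaberdiel \cite{G} predicted that it produces logarithmic modules at $k=-4/3$. Adamovi\'c and Milas \cite{AM} constructed such a module, and the corresponding intertwining operator, by deforming vertex operators with Li's operator $\Delta$ \cite{Li}. The natural home for these modules is the category of weight modules.

For $sl_2$ at an admissible level this category is now well understood. Its fusion rules were predicted in \cite{CR}, logarithmic modules were realized in \cite{A}, and its abelian structure was found in \cite{ACK}. It is a vertex tensor category in the sense of Huang, Lepowsky and Zhang \cite{C}, it is rigid \cite{CMY}, \cite{NORW}, and it is related to a quantum supergroup \cite{CL}. In higher rank there is a tensor structure on ordinary modules \cite{CHY}, a classification of relaxed highest weight modules with finite multiplicities \cite{KR}, and a construction of logarithmic modules for $sl_3$ \cite{ACG}. The monoidal structure of weight modules in rank greater than one was singled out as an open problem in \cite{CRR}. Progress on it has mostly concerned $sl_3$ at levels with denominator $2$ (see \cite{CRR}, \cite{FRR}).

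In this paper we show that in general there is no such vertex tensor structure. Our main result (Theorem \ref{main}) concerns simply-laced $\g$ of rank at least three and any non-critical level $k\notin\Z_{\ge-1}$. This includes all non-integrable admissible levels. It states that {\em no category of $L_k(\g)$--modules which is closed under subquotients and contains the irreducible weight modules with finite-dimensional weight spaces satisfies associativity of intertwining operators.} The category may contain logarithmic modules and modules with infinite multiplicities. We prove that associativity would force it to contain certain modules whose four-point function is, up to elementary factors,
$$ {}_3F_2\left(-k-1,\,-k-1,\,-\tfrac{k+1}{2};\ 1,\,\tfrac{1-k}{2};\ \rho^4\right),\qquad a=\frac{4\rho}{(1+\rho)^2}, $$
where $a$ is the cross-ratio. This function is singular at $a=2$, although the four points are distinct there. The same function shows that the category of all finitely generated weight modules fails associativity in every type of rank at least four, outside an explicit discrete set of levels (Corollary \ref{alltypes}).

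We also treat $sl_3$, and with it every $\g$ not of type $A_1$ or $C_n$. If $2k+3\notin\Z_{\ge0}$, we find three irreducible modules with finite-dimensional weight spaces such that a six-point function of these modules and their duals is singular away from the diagonals (Theorem \ref{six}). In rank two our conclusion is this analytic statement; we do not deduce from it the failure of associativity for two intertwining operators. Among the non-integrable admissible levels of simply-laced Lie algebras, the two theorems leave only $sl_2$, and $sl_3$ with denominator $2$.

Singularities away from the diagonals are familiar from the $SL_2$ model \cite{ZF}, \cite{MO}. There they come from highest weight modules for Borel subalgebras which have no Cartan subalgebra in common, and by \cite{C} they do not occur for weight modules. Our point is that in higher rank they occur even when all modules are weight modules for the same Cartan subalgebra.

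The modules are obtained by averaging $\Delta$--deformations of the vacuum module over an $SL_2$--orbit (Section \ref{sec-mod}). This is a version of Mathieu's twisted localization \cite{Ma}, written in terms of coherent states. It works at all the levels above without any knowledge of singular vectors. It also reduces the correlation functions to averages of powers of free fermion determinants (Section \ref{sec-int}), which we evaluate in closed form in Section \ref{sec-corr}.

\section{Construction of weight modules}\label{sec-mod}

Let $\g$ be a simple Lie algebra with Cartan subalgebra $\h$ and invariant form $(\cdot,\cdot)$, normalized so that long roots have norm $2$. Throughout the paper $k\in\C$, $k\ne-h^\vee$ and $V=L_k(\g)$. Let $U$ be the enveloping algebra of $\widehat\g$ at level $k$, with the anti-automorphism $X(n)^\dagger=-X(-n)$. Let $\la\cdot,\cdot\ra$ be the nondegenerate invariant form on $V$ with $\la\one,\one\ra=1$.

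A {\em generalized module} is a weak $V$--module on which $L(0)$ is locally finite. It is a {\em weight module} if $\h$ acts semisimply. Its {\em weight spaces} are the joint generalized eigenspaces of $\h$ and $L(0)$.

Let $H\in\g$ be semisimple, with $\ad H$ having integral eigenvalues. If also $H\in\h$, we call $H$ a coweight. Put
$$\Delta(H,x)=x^{H(0)}\exp\Big(\sum_{n\ge1}\frac{H(n)}{-n}(-x)^{-n}\Big).$$
By \cite{Li}, the vertex operators $Y(\Delta(H,x)\,\cdot,x)$ define a $V$--module $V^H$ on the space $V$. If $[H,X]=bX$, then on $V^H$ the modes $X(n)$ and $L(n)$ act as
\begin{equation}\label{flow}
X(n+b)+k(H,X)\delta_{n,0},\qquad L(n)+H(n)+\tfrac k2(H,H)\delta_{n,0}.
\end{equation}
Define $\phi_H:U\to\C$ by $\phi_H(u)=\la\one,u\one\ra$, where $u$ acts on $V^H$. Then $\phi_H(u^\dagger)=\phi_{-H}(u)$, and $\phi_{gH}(gu)=\phi_H(u)$ for $g$ in the adjoint group.

Now fix roots $\beta_1,\dots,\beta_r$ of the same length whose subalgebras $\s_i=\mathrm{span}(e_i,\beta_i^\vee,f_i)\cong sl_2$ commute with each other. Only $r=1,2$ will be needed. Assume that
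$$\kappa:=-\tfrac k2(\beta_i^\vee,\beta_i^\vee)\notin\Z_{\le0}.$$
For long roots $\kappa=-k$. Let $H$ be a coweight with $\beta_i(H)=1$ for all $i$. Write $H=H_0+\frac12\sum\beta_i^\vee$, so that $H_0$ commutes with every $\s_i$. The orbit of $H$ under $SL_2^r$ consists of the elements
$$H(P)=H_0+\sum_i(P_i-\tfrac12),$$
where $P_i$ is an idempotent $2\times2$ matrix of rank one and $P_i-\frac12\in\s_i$. For each $u\in U$, $\phi_{H(P)}(u)$ is a regular function of $P$.

Let $p_i$ be the lower right entry of $P_i$. A regular function of $P$ which is invariant under the diagonal torus is a polynomial in the $p_i$. For $\mu\in\C^r$, define a linear functional $\E$ on regular functions of $P$ as follows. It vanishes on functions which transform by a nontrivial character of the torus, and
\begin{equation}\label{beta}
\E\prod_ip_i^{b_i}(1-p_i)^{c_i}=\prod_i\frac{(\mu_i)_{b_i}(\kappa-\mu_i)_{c_i}}{(\kappa)_{b_i+c_i}} .
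\end{equation}
Here $(x)_n=x(x+1)\cdots(x+n-1)$. These are the moments of beta distributions, so the definition is consistent. Set
$$\phi(u)=\E\,\phi_{H(P)}(u).$$
This is a polynomial in $\mu$ for each $u$.

\begin{lemma}\label{berezin}
Let $\mu_i=-j_i$ with $j_i\in\Z_{\ge0}$, and put $e^j=\prod e_i^{j_i}$, $f^j=\prod f_i^{j_i}$. Then $\phi_H(e^jf^j)\ne0$ and
$$\phi(u)=\phi_H(e^juf^j)/\phi_H(e^jf^j).$$
\end{lemma}

\begin{proof}
We write the proof for $r=1$; in general one uses one pair of variables for each root. By (\ref{flow}), in $V^H$ we have $e\one=0$, $\beta^\vee\one=-\kappa\one$ and $\la\one,fV^H\ra=0$. Let $s,t$ be formal variables, and let $g=\exp(tf)\exp(-se/(1+st))$. Then $gH=H(P)$, where
$$P=\frac1{1+st}\begin{pmatrix}1&s\\ t&st\end{pmatrix}.$$
The Gauss decomposition of $g^{-1}$ has the form $\exp(t'f)(1+st)^{-\beta^\vee}\exp(se)$. Hence
$$(1+st)^{-\kappa}\phi_{H(P)}(u)=\phi_H(\exp(se)\,u\exp(tf)).$$
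Compare the coefficients of $(st)^j$. On the left, only the torus invariant part of $\phi_{H(P)}(u)$ contributes, and the monomial $p^b$ contributes
$$\binom{-\kappa-b}{j-b}=\binom{-\kappa}{j}\frac{(-j)_b}{(\kappa)_b}.$$
Thus $\binom{-\kappa}{j}\phi(u)=\phi_H(e^juf^j)/j!^2$. The binomial coefficient is nonzero and $\phi(1)=1$. The lemma follows.
\end{proof}

Define
$$M=M(H;\beta;\mu)=U/\{u\in U:\phi(Uu)=0\},$$
and let $m\in M$ be the image of $1$. Put $M^\vee=M(-H;-\beta;\mu)$, with generator $m^\vee$. Its defining functional is $u\mapsto\phi(u^\dagger)$. Therefore $\la u_1m^\vee,u_2m\ra=\phi(u_1^\dagger u_2)$ is a nondegenerate invariant pairing between $M^\vee$ and $M$.

\begin{theorem}\label{module}
$M$ is a weight module for $V$. For $A\in\h$ and $n\ge0$ we have
$$A(n)m=\delta_{n,0}\lambda(A)m,\qquad L(n)m=\delta_{n,0}h_Mm,$$
where $\lambda=k(H,\cdot)+\sum\mu_i\beta_i$ and $h_M=\frac k2(H,H)$.
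\end{theorem}

\begin{proof}
If an element of $U$ acts on $\one$ by the same scalar in all the modules $V^{H(P)}$, then it acts on $m$ by this scalar. By (\ref{flow}) we get $X(n)m=0$ for $n\gg0$. So $M$ is a module for the universal affine vertex algebra.

A mode of a vertex operator acts on $um$ as a finite sum in $U$, and the same finite sum can be used for $u\one$ in every $V^{H(P)}$. Hence the maximal ideal acts on $M$ by zero. In the same way (\ref{flow}) gives the formula for $L(n)m$. The eigenvalues of $\ad H(P)$ on $\h+\sum\s_i$ are $0,\pm1$, so $A(n)m=0$ for $n\ge1$.

Finally, Lemma \ref{berezin} gives $\phi(uA)=\lambda(A)\phi(u)$ for $\mu\in\Z_{\le0}^r$. Both sides are polynomials in $\mu$, so this holds for all $\mu$.
\end{proof}

\begin{theorem}\label{irred}
If $r=1$ and $\beta$ is a long root, then $M$ is irreducible and its weight spaces are finite-dimensional.
\end{theorem}

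\begin{proof}
For $[H_0,X]=bX$, give $X(n)$ the degree $n+b$. This grading is induced by $H_0(0)-L(0)$.

Since $\beta$ is long, the $\s_1$--module $\g$ is the sum of $\s_1$, a sum of two-dimensional modules, and the centralizer $\mathfrak z$ of $\s_1$. On these three summands we have $b=0$, $b\in\frac12+\Z$ and $b\in\Z$, respectively. The corresponding eigenvalues of $\ad H(P)$ are $0,\pm1$; $b\pm\frac12$; and $b$.

So by (\ref{flow}) all modes of positive degree annihilate $\one$ in every $V^{H(P)}$. The modes of degree zero coming from $\mathfrak z$ act on $\one$ by scalars independent of $P$, and so does the Casimir element of $\s_1$. The same statements then hold for $m$. Hence $M=U(\widehat\g_{<0})U(\s_1)m$, and the weight spaces of $U(\s_1)m$ are one-dimensional. Every homogeneous component of $U(\widehat\g_{<0})$ is finite-dimensional. Thus all weight spaces of $M$ are finite-dimensional, and that of $m$ is $\C m$.

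By the definition of $M$, a nonzero submodule pairs nontrivially with $m^\vee$. It therefore contains $m$.
\end{proof}

\begin{remark}
For $\g=sl_n$ and $\ad H$ with eigenvalues $0,\pm1$, all positive modes annihilate $m$. The modules in Theorem \ref{irred} are then relaxed highest weight modules, as in \cite{KR}.
\end{remark}

\section{Intertwining operators}\label{sec-int}

Let $M$ be as in Theorem \ref{module}. We use only the two intertwining operators which come from the module structure. The first is
$$\cY(w,x)v=e^{xL(-1)}Y(v,-x)w,\qquad\text{of type }\binom{M}{M\ V}.$$
The second is its adjoint $\cE$, of type $\binom{V}{M\ M^\vee}$ (cf. \cite{FHL}):
$$\la\cE(w,x)w^\vee,v\ra=\big\la w^\vee,\cY\big(e^{xL(1)}e^{\pi i(L(0)-h_M)}x^{-2L(0)}w,x^{-1}\big)v\big\ra .$$
This construction requires only the invariant pairing and the local nilpotence of $L(1)$. The latter holds because $L(1)m=0$, and a product of a fixed number of modes annihilates $m$ once the sum of their indices is large.

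Since $m$ and $m^\vee$ are primary, $\cE(m,x)m^\vee=x^{-2h_M}\Psi(x)$, where $\Psi(x)\in V[[x]]$ is given by
\begin{equation}\label{psi}
\la\Psi(x),v\ra=\la m^\vee,Y(v,-x^{-1})m\ra .
\end{equation}
For $A\in\g$ put
$$\Psi_A(x)=\exp\Big(\sum_{n\ge1}\frac{A(-n)}{n}x^n\Big)\one .$$
For the module $V^H$ and the vector $\one$, the right hand side of (\ref{psi}) is $\la\one,\Delta(H,-x^{-1})v\ra=\la\Psi_H(x),v\ra$. Therefore
\begin{equation}\label{average}
\Psi(x)=\E\,\Psi_{H(P)}(x).
\end{equation}

The next formulas are standard consequences of the boson-fermion correspondence. All expressions are power series in $x_i$ or $x$.

\begin{lemma}\label{wick}
Consider the universal affine vertex algebra of $gl_n$ with the trace form, at level $k$.

(i) Let $P_i=\xi_i\eta_i$, where $\xi_i$ is a column, $\eta_i$ is a row and $\eta_i\xi_i=1$. Put $w_i=z_i+x_i$. Then
$$\la\one,Y(\Psi_{P_1}(x_1),z_1)\cdots Y(\Psi_{P_l}(x_l),z_l)\one\ra=\det\Big(\frac{x_i}{w_i-z_j}\,\eta_j\xi_i\Big)^k .$$

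(ii) For idempotents $P,P'$ of any rank,
$$\la\Psi_{P'}(s),\Psi_P(x)\ra=\det(1-sxP'P)^k.$$
\end{lemma}

\begin{proof}
All coefficients are polynomials in $k$. The diagonal map into a tensor product of affine vertex algebras sends $\Psi_P$ to $\Psi_P\otimes\Psi_P$. So it is enough to take $k=1$.

We then use fermions with $\psi_\xi(w)\psi^*_\eta(z)\sim\eta\xi/(w-z)$. The boson-fermion correspondence (see \cite{Kac}) gives
$$Y(\Psi_{P_i}(x),z)=x\,\psi_{\xi_i}(z+x)\psi^*_{\eta_i}(z),$$
and (i) is Wick's theorem.

For (ii), write $P=\sum\xi_i\eta_i$ with $\eta_j\xi_i=\delta_{ij}$. Then $\Psi_P(x)=\prod_ix\psi_{\xi_i}(x)\psi^*_{\eta_i}(0)\one$. The operator $\exp(-\sum_{n\ge1}P'(n)s^n/n)$ fixes $\one$, commutes with $\psi_\eta^*(0)$ on these vectors, and conjugates $\psi_\xi(x)$ into $\psi_{(1-sxP')\xi}(x)$. Wick's theorem gives $\det(\eta_j(1-sxP')\xi_i)$, which is the required determinant.
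\end{proof}

\section{Correlation functions associated to subalgebras $sl_3$ and $sl_4$}\label{sec-corr}

Let $n\in\{3,4\}$, and let $\s\cong sl_n$ be a subalgebra of $\g$ generated by root vectors. Its roots $\beta_i=\epsilon_i-\epsilon_{i+1}$, $i\in\Z/n\Z$, form a cycle. The level of $\s$ is $-\kappa$. From now on we assume that
\begin{equation}\label{kappa}
\kappa\notin\Z_{\le1}.
\end{equation}

We regard $P_i=\xi_i\eta_i$ as an $n\times n$ matrix supported on the ordered pair of coordinates $(i,i+1)$. Then $\eta_j\xi_i=0$ unless $j\in\{i,i\pm1\}$, and
$$(\eta_{i+1}\xi_i)(\eta_i\xi_{i+1})=p_i(1-p_{i+1}).$$
Let $C$ be a matrix of variables with $C_{ii}=1$, and put $a_i=C_{i,i+1}C_{i+1,i}$. Define the formal power series
$$F_n=\E\det(C_{ij}\,\eta_j\xi_i)^{-\kappa},$$
where $\E$ is applied to $P_1,\dots,P_n$ independently, with parameters $\mu_1,\dots,\mu_n$.

\begin{proposition}\label{cycle}
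We have
$$F_n=\sum_{\ell\ge0}d_\ell\prod_{i=1}^nf_\ell(\mu_i,\kappa-\mu_{i+1};a_i),$$
where
$$d_\ell=\frac{2\ell+\kappa-1}{\kappa-1}\Big(\frac{(\kappa-1)_\ell}{\ell!}\Big)^2,$$
$$f_\ell(\mu,\nu;a)=\frac{(\mu)_\ell(\nu)_\ell}{(\kappa)_{2\ell}}\,a^\ell\,{}_2F_1(\mu+\ell,\nu+\ell;\kappa+2\ell;a).$$
\end{proposition}

\begin{proof}
The coefficients on both sides are rational in $\kappa$, so we may assume that $\kappa\ge2$ is an integer. Write the matrix as $1+X$. Let $g_1,\dots,g_n$ be independent standard complex Gaussian vectors in $\C^\kappa$. Then $\det(1+X)^{-\kappa}$ is the expectation of $\exp(-\sum X_{ij}g_i^*g_j)$.

The torus acting on $P_i$ multiplies $X_{i,i+1}$ and $X_{i+1,i}$ by inverse characters and fixes the other entries. So $\E$ retains only the terms
$$\prod_i\frac1{b_i!^2}\big(a_ip_i(1-p_{i+1})\,|g_i^*g_{i+1}|^2\big)^{b_i},\qquad b_i\ge0 .$$
Put $v_i=g_i/|g_i|$. The expectation of $|g_i|^{2(b_{i-1}+b_i)}$ is $(\kappa)_{b_{i-1}+b_i}$, and this cancels the denominator in (\ref{beta}). We obtain
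\begin{equation}\label{trace}
F_n=\sum_{b}\ \prod_i\frac{(\mu_i)_{b_i}(\kappa-\mu_{i+1})_{b_i}}{b_i!^2}a_i^{b_i}\ \operatorname{Tr}(T_{b_1}\cdots T_{b_n}),
\end{equation}
where $T_b$ is the integral operator with kernel $|v^*w|^{2b}$ on $\C\mathbb P^{\kappa-1}$, with its invariant probability measure.

The space $L^2(\C\mathbb P^{\kappa-1})$ is the multiplicity-free sum of irreducible $U(\kappa)$--modules of dimensions $d_\ell$, $\ell\ge0$. Their zonal functions are Jacobi polynomials $Q_\ell$ in $t=|v^*w|^2$, orthogonal for the probability density $(\kappa-1)(1-t)^{\kappa-2}$ (see \cite{Ko}). With $Q_\ell(1)=1$, Rodrigues' formula reads
$$(1-t)^{\kappa-2}Q_\ell(t)=\frac{(-1)^\ell}{(\kappa-1)_\ell}\frac{d^\ell}{dt^\ell}\big(t^\ell(1-t)^{\ell+\kappa-2}\big).$$
Integration by parts shows that $T_b$ acts on the $\ell$-th summand by
$$(\kappa-1)\int_0^1t^bQ_\ell(t)(1-t)^{\kappa-2}dt=\frac{b!^2}{(b-\ell)!\,(\kappa)_{b+\ell}},$$
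which is zero for $\ell>b$. Substitute this in (\ref{trace}) and sum over $b$.
\end{proof}

We now specialize the parameters:
\begin{equation}\label{mu}
\mu_1=\mu_3=\frac\kappa2,\qquad\mu_2=\mu_4=\frac{\kappa-1}2 .
\end{equation}
We also write $a_i=4\rho_i/(1+\rho_i)^2$. This identifies the disc $|\rho_i|<1$ with $\C\setminus[1,\infty)$.

\begin{proposition}\label{closed}
(i) If $n=4$ and all $\rho_i$ are equal to $\rho$, then
$$F_4=\frac{(1+\rho)^{4\kappa-2}}{(1-\rho)^2}\,G_4(\rho^4),\qquad G_4(y)=\sum_{\ell\ge0}\frac{\kappa-1}{2\ell+\kappa-1}\Big(\frac{(\kappa-1)_\ell}{\ell!}\Big)^2y^\ell .$$

(ii) If $n=3$, then
$$F_3=\frac{(1+\rho_1)^\kappa(1+\rho_2)^{\kappa-1}(1+\rho_3)^\kappa}{1-\rho_1}\,G_3(\rho_1\rho_2\rho_3;\rho_3),$$
where
$$G_3(y;\rho)=\sum_{\ell\ge0}\Big(\frac{(\kappa-1)_\ell}{\ell!}\Big)^2\frac{(\frac\kappa2)_\ell}{(\frac{\kappa+1}2)_\ell}\,{}_2F_1\big(\tfrac\kappa2+\ell,\tfrac12;\tfrac{\kappa+1}2+\ell;\rho^2\big)\,y^\ell .$$

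(iii) The series $G_4$ and $G_3$ are holomorphic for $|y|<1$, $|\rho|<1$. Their coefficients of $y^\ell$ are asymptotic to nonzero multiples of $\ell^{2\kappa-5}$ and $\ell^{2\kappa-9/2}$, respectively.
\end{proposition}

\begin{proof}
We use Gauss' quadratic transformation \cite[Section 3.1]{AAR},
$${}_2F_1\Big(b',b;2b;\frac{4\rho}{(1+\rho)^2}\Big)=(1+\rho)^{2b'}{}_2F_1\big(b',b'-b+\tfrac12;b+\tfrac12;\rho^2\big),$$
with $b=\frac\kappa2+\ell$ and $b'=b+\varepsilon$. Since $(\kappa)_{2\ell}=4^\ell(\frac\kappa2)_\ell(\frac{\kappa+1}2)_\ell$, it gives
$$f_\ell\big(\tfrac\kappa2+\varepsilon,\tfrac\kappa2;a\big)=(1+\rho)^{\kappa+2\varepsilon}\frac{(\frac\kappa2+\varepsilon)_\ell}{(\frac{\kappa+1}2)_\ell}\,\rho^\ell\,{}_2F_1\big(b+\varepsilon,\varepsilon+\tfrac12;b+\tfrac12;\rho^2\big).$$
For $\varepsilon=\frac12$ this equals $(1+\rho)^\kappa\rho^\ell/(1-\rho)$. For $\varepsilon=-\frac12$ it equals $\frac{\kappa-1}{2\ell+\kappa-1}(1+\rho)^{\kappa-1}\rho^\ell$.

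With the choice (\ref{mu}), the factors in Proposition \ref{cycle} have $\varepsilon=\frac12,-\frac12,\frac12,-\frac12$ for $n=4$, and $\varepsilon=\frac12,-\frac12,0$ for $n=3$. This proves (i) and (ii).

For $\operatorname{Re}b>0$ we have $|(b)_j/(b+\frac12)_j|\le1$. By dominated convergence, ${}_2F_1(b,\frac12;b+\frac12;\rho^2)\to(1-\rho^2)^{-1/2}$ as $\ell\to\infty$, locally uniformly in $|\rho|<1$. Now (iii) follows from Stirling's formula. The constants are nonzero by (\ref{kappa}).
\end{proof}

\begin{lemma}\label{abel}
Let $G(y)=\sum c_\ell y^\ell$, where $c_\ell\sim c\,\ell^{-s-1}$ with $c\ne0$ and $s\in\C$. Then $G$ does not extend holomorphically to $y=1$. If $G(1-t^2)$, defined for small $t>0$, extends holomorphically to $t=0$, then $s\in\frac12+\Z_{\ge0}$.
\end{lemma}

\begin{proof}
For an integer $N>\operatorname{Re}s$, comparison with the binomial series gives
$$G^{(N)}(y)\sim c\,\Gamma(N-s)(1-y)^{s-N}\qquad(y\uparrow1).$$
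This is unbounded, which proves the first assertion.

If $G(1-t^2)$ is holomorphic at $0$, its Taylor series must therefore have odd terms. Let $t^{2j+1}$ be the first one. For large $N$, $G^{(N)}(y)$ is then asymptotic to a nonzero multiple of $(1-y)^{j+1/2-N}$. Hence $s=j+\frac12$.
\end{proof}

It remains to pass from $gl_n$ to $\g$. For pairs of points $(w_i,z_i)$ put
\begin{equation}\label{cross}
a_{ij}=\frac{(w_i-z_i)(w_j-z_j)}{(w_i-z_j)(w_j-z_i)} .
\end{equation}

\begin{proposition}\label{corr}
(i) Let $n=3$, and let $H_i$ be coweights with $\beta_i(H_i)=1$. Let $\Psi_i$ be the series (\ref{psi}) of the module $M(H_i;\beta_i;\mu_i)$. For some constants $c_i$,
$$\Big\la\one,\prod_{i=1}^3Y(\Psi_i(w_i-z_i),z_i)\one\Big\ra=F_3\prod_{i=1}^3(1-a_i)^{c_i},\qquad a_i=a_{i,i+1}.$$

(ii) Let $n=4$, and let $H,H'$ be coweights with $\beta_1(H)=\beta_3(H)=1$ and $\beta_2(H')=\beta_4(H')=1$. Let $\Psi,\Psi'$ be the series of the modules
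\begin{equation}\label{MN}
M=M(H;\beta_1,\beta_3;\mu_1,\mu_3),\qquad N=M(H';\beta_2,\beta_4;\mu_2,\mu_4).
\end{equation}
For some constant $c$,
$$\la\Psi'(1/z),\Psi(x)\ra=(1-a)^cF_4,\qquad a_1=\dots=a_4=a=x/z .$$
\end{proposition}

\begin{proof}
By Theorem \ref{module} and the commutator formula, each of these series $\Psi$ satisfies $A(0)\Psi=0$ and $A(j)\Psi=\lambda(A)x^j\Psi$ for $A\in\h$, $j\ge1$. Since $k\ne0$, we can define $\nu\in\h$ by $k(\nu,\cdot)=\lambda$. Then
$$\Psi(x)=\exp\Big(\sum_{j\ge1}\nu(-j)x^j/j\Big)\Omega(x),$$
where $\Omega$ has coefficients in the commutant of the Heisenberg subalgebra generated by $\h$.

The correlation functions thus factor into a function of the $\Omega$'s and a Heisenberg part. The latter is $\prod_{i<j}(1-a_{ij})^{k(\nu_i,\nu_j)}$ in case (i), and $(1-a)^{k(\nu,\nu')}$ in case (ii).

Let $\bar P\in\s$ be the traceless part of $P_i$, of $P_1+P_3$, or of $P_2+P_4$, according to the module. Then $H(P)-\bar P$ is a constant element of $\h$ which commutes with $\bar P$. So replacing $\Psi=\E\Psi_{H(P)}$ by $\E\Psi_{\bar P}$ changes only $\nu$, and hence only the exponents in the Heisenberg part. Restoring the trace, that is, passing from $sl_n$ to $gl_n$, contributes another factor of the same form.

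We may now apply Lemma \ref{wick} at level $-\kappa$. In case (i) it gives $F_3$ with $C_{ij}=(w_i-z_i)/(w_i-z_j)$. In case (ii) it gives the average of $\det(1-a(P_2+P_4)(P_1+P_3))^{-\kappa}$. By the Schur complement formula, this is $F_4$ with $C_{i,i\pm1}=a$ for odd $i$ and $C_{i,i\pm1}=1$ for even $i$.
\end{proof}

\section{Failure of associativity in rank at least three}\label{sec-ass}

Let $\cC$ be a class of generalized $V$--modules. We say that $\cC$ is {\em associative} if the following holds. For all (logarithmic) intertwining operators $\cY_1,\cY_2$ among modules in $\cC$, of types $\binom{W_4}{W_1\,W_5}$ and $\binom{W_5}{W_2\,W_3}$, there are $W\in\cC$ and intertwining operators $\cY^1,\cY^2$ of types $\binom{W_4}{W\,W_3}$ and $\binom{W}{W_1\,W_2}$, such that the series
$$\la w_4',\cY_1(w_1,z)\cY_2(w_2,x)w_3\ra,\qquad\la w_4',\cY^1(\cY^2(w_1,z-x)w_2,x)w_3\ra$$
converge absolutely for $|z|>|x|>0$ and for $|x|>|z-x|>0$, respectively, and agree on the common domain. Here $w_i\in W_i$ are arbitrary, and $w_4'$ lies in the graded dual of $W_4$.

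As usual, the powers of logarithms in each operator are assumed to be bounded, and the exponents to be real or to lie in finitely many cosets of $\Z$. A convergent series is then determined by its sum. This is the property which defines the associativity isomorphisms in \cite{HLZ}. In particular, {\em every vertex tensor category is associative.}

\begin{theorem}\label{four}
Assume that $\g$ contains a subalgebra $\s\cong sl_4$ as in Section \ref{sec-corr}, and that (\ref{kappa}) holds. Let $M,N$ be the modules (\ref{MN}), with the parameters (\ref{mu}). Then no class containing $V$, $M$, $M^\vee$ and $N$ is associative.
\end{theorem}

\begin{proof}
Let $m'$ be the generator of $N$ and let $\cY$ be the operator of type $\binom{N}{N\,V}$. By (\ref{psi}) and Proposition \ref{corr},
$$\la m'^\vee,\cY(m',z)\cE(m,x)m^\vee\ra=x^{-2h_M}\la\Psi'(1/z),\Psi(x)\ra=x^{-2h_M}(1-a)^cF_4,$$
where $a=x/z$. By Proposition \ref{closed}, $F_4$ is holomorphic on $\C\setminus[1,\infty)$.

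The domain $|x|>|z-x|>0$ is given by $\operatorname{Re}a>\frac12$, $a\ne1$. Suppose that the product is equal to an iterate which converges there. Then $F_4$ extends holomorphically from the upper half-plane to a neighborhood of $a=2$.

This boundary point is $\rho=\sqrt{-1}$. At this point $y=\rho^4$ is a local coordinate and takes the value $1$, and the prefactor in Proposition \ref{closed}(i) is holomorphic and nonzero. So $G_4$ extends holomorphically to $y=1$. This contradicts Proposition \ref{closed}(iii) and Lemma \ref{abel}.
\end{proof}

\begin{corollary}\label{alltypes}
The category of finitely generated weight modules for $L_k(\g)$ is not associative in the following cases:

(i) $\g$ has rank at least three, is not of type $C$, and $k\notin\Z_{\ge-1}$;

(ii) $\g$ is of type $C_n$ with $n\ge4$, and $2k\notin\Z_{\ge-1}$.
\end{corollary}

\begin{proof}
In case (i) the long roots contain a system of type $A_3$, and $\kappa=-k$. In case (ii) take a Levi subalgebra of type $A_3$, for which $\kappa=-2k$. Apply Theorem \ref{four} with $H=-\beta_2^\vee$ and $H'=-\beta_1^\vee$.
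\end{proof}

Theorem \ref{irred} does not apply to $M$ and $N$, so one might hope to avoid these modules by choosing a smaller category. The next result shows that fusion produces them from the irreducible modules of Theorem \ref{irred}. In it, $\beta_1$ and $\beta_2$ denote an arbitrary pair of long roots as in Section \ref{sec-mod}.

\begin{proposition}\label{forced}
Let $H_1,H_2$ be coweights with $\beta_i(H_j)=\delta_{ij}$, and put $R_i=M(H_i;\beta_i;\mu_i)$. Let $\cC$ be associative and closed under subquotients. If $\cC$ contains $V$, $R_1$, $R_1^\vee$ and $R_2$, then it contains $M(H_1+H_2;\beta_1,\beta_2;\mu_1,\mu_2)$.
\end{proposition}

\begin{proof}
Let $m_i$ be the generator of $R_i$. The elements $K_i=H_i(P_i)$ commute, and $c=k(K_1,K_2)$ does not depend on $P_1,P_2$. For $X_1,\dots,X_s\in\g$, write $X_j[\zeta]=\sum_nX_j(n)\zeta^{-n-1}$ and consider
\begin{align*}
\mathcal G&=\la m_2^\vee,X_1[\zeta_1]\cdots X_s[\zeta_s]\,\cY(m_2,z)\cE(m_1,x)m_1^\vee\ra\\
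&=x^{-2h_{R_1}}\la m_2^\vee,X_1[\zeta_1-z]\cdots X_s[\zeta_s-z]\,Y(\Psi_1(x),-z)m_2\ra .
\end{align*}
By (\ref{average}) and the definition of $R_2$, this is the average over $P_1,P_2$ of the same expression with $\Psi_1$ replaced by $\Psi_{K_1}$ and $R_2$ replaced by $V^{K_2}$.

We have $\Delta(K_2,-z)\Psi_{K_1}(x)=(1-x/z)^c\Psi_{K_1}(x)$. Now use the translation invariance of vacuum expectation values, and move the exponential in $\Psi_{K_1}$ to the left. We get
$$\mathcal G=x^{-2h_{R_1}}(1-x/z)^c\;\E\,\la\one,\widetilde X_1[\zeta_1]\cdots\widetilde X_s[\zeta_s]\one\ra,$$
where, for $[K_i,X]=b_iX$,
$$\widetilde X[\zeta]=(\zeta-z)^{b_2}(\zeta-x)^{b_1}\zeta^{-b_1}X[\zeta]+k\Big(X,\frac{K_2}{\zeta-z}+\frac{K_1}{\zeta-x}-\frac{K_1}{\zeta}\Big).$$
Only terms of total $\ad K_1$--weight zero contribute, so we may replace $\zeta^{-b_1}$ by $(\zeta/x)^{-b_1}$.

Put $z=x+y$ and $\zeta_j=x+u_j$, and expand in the domain $|x|>|u_1|>\dots>|u_s|>|y|$. In the variable $u=\zeta-x$, the current $\widetilde X$ becomes a power series in $y$ and $1/x$. Its constant term is
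$$u^{b_1+b_2}X[u]+k(X,K_1+K_2)u^{-1},$$
which is the current of the module $V^{K_1+K_2}$. Hence the coefficient of $x^{-2h_{R_1}-c}y^c$ in $\mathcal G$ is $\phi(X_1[u_1]\cdots X_s[u_s])$, where $\phi$ is the functional defining $M(H_1+H_2;\beta_1,\beta_2;\mu_1,\mu_2)$.

By associativity, the product of $\cY$ and $\cE$ equals an iterate of operators $\cY^1,\cY^2$ through some $W\in\cC$. The Jacobi identity expresses functions with currents inserted as finite sums of functions without currents, with rational coefficients. These expressions are the same for products and for iterates. So the above expansion of $\mathcal G$ equals
$$\la m_2^\vee,\cY^1\big(X_1[u_1]\cdots X_s[u_s]\,\cY^2(m_2,y)m_1,\,x\big)m_1^\vee\ra .$$
Let $w\in W$ be the coefficient of $y^c(\log y)^0$ in $\cY^2(m_2,y)m_1$. Let $w'\in W^*$ be the coefficient of $x^{-2h_{R_1}-c}(\log x)^0$ in $\la m_2^\vee,\cY^1(\,\cdot\,,x)m_1^\vee\ra$. Then $w'(uw)=\phi(u)$ for all $u\in U$. Thus the module defined by $\phi$ is a quotient of the submodule $Uw$ of $W$.
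\end{proof}

Here is our main result.

\begin{theorem}\label{main}
Let $\g$ be simply-laced of rank at least three, or of type $B_n$ with $n\ge4$. Let $k\notin\Z_{\ge-1}$ and $k\ne-h^\vee$. Let $\cC$ be a class of generalized $L_k(\g)$--modules which is closed under subquotients and contains all irreducible weight modules with finite-dimensional weight spaces. Then $\cC$ is not associative. In particular, it is not a vertex tensor category.
\end{theorem}

\begin{proof}
The Dynkin diagram of $\g$ contains a chain $\beta_1,\beta_2,\beta_3$ of long simple roots. They generate $\s\cong sl_4$ with $\kappa=-k$, so (\ref{kappa}) holds. Since these roots are simple, there are coweights $H_1,\dots,H_4$ of $\g$ such that $\ad H_i$ acts on $\s$ as the matrix unit $E_{ii}$. Then $\beta_i(H_i)=1$ and $\beta_{i+2}(H_i)=0$.

Take the parameters (\ref{mu}) and put $R_i=M(H_i;\beta_i;\mu_i)$. By Theorem \ref{irred}, all $R_i$ and $R_i^\vee$ lie in $\cC$, as does $V$.

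Assume that $\cC$ is associative. Apply Proposition \ref{forced} to the pairs $(R_1,R_3)$, $(R_1^\vee,R_3^\vee)$ and $(R_2,R_4)$. We find that $\cC$ contains the modules $M$, $M^\vee$ and $N$ of (\ref{MN}), with $H=H_1+H_3$ and $H'=H_2+H_4$. This contradicts Theorem \ref{four}.
\end{proof}

\begin{remark}
The proof uses only $V$ and the eight modules $R_i$, $R_i^\vee$. For $\g=sl_n$ these can be chosen to be relaxed highest weight modules. The same proof applies to classes of modules for the universal affine vertex algebra.
\end{remark}

\section{The affine vertex algebra $L_k(sl_3)$}\label{sec-six}

In all known constructions of vertex tensor categories, correlation functions satisfy differential equations whose singularities lie on the diagonals (cf. \cite{H}). They therefore continue analytically along every path of configurations of distinct points. This is also one of the genus-zero axioms of conformal field theory. We now show that it fails already for $sl_3$.

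Assume that $\g$ is not of type $A_1$ or $C_n$, $n\ge2$. Then its long roots contain a system of type $A_2$. Let $\s\cong sl_3$ be the corresponding subalgebra, so that $\kappa=-k$. Choose coweights $H_i$ with $\beta_i(H_i)=1$, for instance $H_i=-\beta_{i+1}^\vee$. Put $R_i=M(H_i;\beta_i;\mu_i)$, with the parameters (\ref{mu}).

By Theorem \ref{irred}, the $R_i$ and $R_i^\vee$ are irreducible and have finite-dimensional weight spaces. For $\g=sl_3$, the choice $H_i=E_{ii}-\frac13$ gives relaxed highest weight modules.

\begin{theorem}\label{six}
Assume that $2k+3\notin\Z_{\ge0}$ and $k\ne-h^\vee$. The six-point function
$$\mathcal F=\Big\la\one,\prod_{i=1}^3Y\big(\cE(m_i,w_i-z_i)m_i^\vee,z_i\big)\one\Big\ra$$
converges when the $|w_i-z_i|$ are nonzero and small. It does not extend to a multivalued holomorphic function on the space of configurations of six distinct points. More precisely, one of its branches is singular at a configuration in which a M\"obius involution exchanges $w_i$ and $z_i$ for all $i$.
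\end{theorem}

\begin{proof}
The assumption on $k$ implies (\ref{kappa}). By Propositions \ref{corr} and \ref{closed}, $\mathcal F$ is the product of $G_3(\rho_1\rho_2\rho_3;\rho_3)$ and of factors which are multivalued, holomorphic and nowhere zero on the configuration space. This proves convergence.

The function $G_3$ depends only on cross-ratios, so we may use points of $\mathbb P^1$. A fixed M\"obius transformation will move the path constructed below away from $\infty$.

Fix a small $r>0$, and let $(w_1,z_1)=(1,-1)$ and $(w_3,z_3)=(r,-r)$. Then $\rho_3=r$. The coordinates
$$u=\frac2{w_2-z_2},\qquad v=\frac{-2w_2z_2}{w_2-z_2},\qquad t=\frac{w_2+z_2}{w_2-z_2}$$
identify the pairs of distinct points $(w_2,z_2)$ in $\mathbb P^1$ with the quadric $t^2+uv=1$. From (\ref{cross}) we get
$$\rho_1+\rho_1^{-1}=u+v,\qquad\rho_2+\rho_2^{-1}=ru+v/r .$$
The six points are distinct exactly when neither of these two numbers is $\pm2$.

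Consider the curve
$$u=\frac{\sqrt{-1}\,(\sigma-\sigma^{-1})}{1-r},\qquad v=-ru .$$
On it we can take $\rho_1=\sqrt{-1}\,\sigma$ and $\rho_2=-\sqrt{-1}\,\sigma$. Then $y:=\rho_1\rho_2\rho_3=r\sigma^2$, and
\begin{equation}\label{t}
t^2=1-uv=\frac{(1-y)(y-r^2)}{y(1-r)^2}.
\end{equation}
Let $\sigma$ increase from a very small positive value to $r^{-1/2}$, and let $t$ be a continuous solution of (\ref{t}). The six points remain distinct along this path, including its endpoint.

At the start, after rescaling by $r^{-1/2}$, the three pairs are concentrated near $\infty$, near $\pm1$ and near $0$. So, up to a M\"obius transformation, the path starts in the domain of convergence. Along the path $y$ increases to $1$. By Proposition \ref{closed}(iii), the continuation of $\mathcal F$ is $G_3(y;r)$ times a holomorphic nonvanishing factor.

At the endpoint $t=0$, that is, $w_2=-z_2$. Thus the involution $\zeta\mapsto-\zeta$ exchanges the two points of each pair. By (\ref{t}), $\sqrt{1-y}$ is a local coordinate on our curve at the endpoint.

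Suppose that $\mathcal F$ is holomorphic there. Then Lemma \ref{abel} applies to $G_3(\,\cdot\,;r)$ with $s=\frac72-2\kappa=\frac72+2k$. It gives $2k+3\in\Z_{\ge0}$, a contradiction.
\end{proof}

\begin{remark}
The excluded levels agree with the known good cases. At $k=-1$ we have $d_\ell=0$ for $\ell\ge1$, and both singularities disappear. This is as expected from the realization of $L_{-1}(sl_n)$ by bosonic ghosts \cite{AP}. For $sl_3$ at $k=-3/2,-1/2,\dots$, which include the admissible levels with denominator $2$, the exponent $\frac72+2k$ is a positive half-integer. The ramification (\ref{t}) then cancels the leading singularity.
\end{remark}

Let $\g$ be simply-laced and let $k$ be admissible and non-integral. Theorems \ref{main} and \ref{six} leave only $sl_2$, and $sl_3$ with denominator $2$. By Arakawa's description of the associated variety of $L_k(\g)$ \cite{Ar}, these are exactly the cases in which its dimension is twice the rank of $\g$. We expect the same criterion in all types. We have not proved the positive direction, and our results in types $B_3$, $C_n$, $F_4$ and $G_2$ are partial.

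\begin{conjecture}
Let $k$ be an admissible level. The irreducible weight modules for $L_k(\g)$ with finite-dimensional weight spaces lie in a vertex tensor category if and only if the associated variety of $L_k(\g)$ has dimension at most $2\operatorname{rank}\g$.
\end{conjecture}

\end{document}
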